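\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\PC}{\mathrm{PC}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\dom}{\operatorname{dom}}

\begin{document}

\title{A Separation of Pool Resolution and Clause Learning\\ from General Resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that pool resolution does not polynomially simulate general resolution. There are formulas with resolution refutations of size $s$ whose pool refutations require size $s^{\Omega(\log\log s/\log\log\log s)}$. The bound also holds for regWRTI, the system of Buss, Hoffmann and Johannsen that captures DPLL with clause learning and without restarts. We also prove that regWRTI simulates resolution with quasipolynomial overhead, and that pool resolution with degenerate inferences simulates it with polynomial overhead.
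\end{abstract}

\section{Introduction}

A SAT solver based on DPLL with clause learning produces a resolution refutation whenever its input is unsatisfiable. If it may restart freely and makes the right decisions, it can match any resolution refutation up to a polynomial~\cite{BKS,PD}. It has been a long-standing question whether the restarts are needed.

Several proof systems were introduced to study this question. In each, a refutation is a tree that resolves on no variable twice along a branch, and clauses derived earlier may be reused as lemmas. Pool resolution is due to Van Gelder~\cite{VG} and was studied further by Hertel et al.~\cite{HBPV}. It has been defined both with and without ``degenerate'' inferences; following Bonet and Buss~\cite{BB}, we use the plain name for the version without them. Buss, Hoffmann and Johannsen~\cite{BHJ} defined the systems regWRTI and regWRTL. They proved that regWRTI is polynomially equivalent to non-greedy DPLL with clause learning by unit propagation, and that regWRTL is equivalent to DPLL with a more general form of learning.

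The natural candidates for separating these systems from resolution were the formulas known to be hard for regular resolution~\cite{AJPU,Urq}. Bonet and Buss~\cite{BB} showed that one such family, the guarded graph tautologies, has polynomial size pool refutations with input lemmas. The same was then shown for the guarded pebbling tautologies~\cite{BBJ} and the Stone tautologies~\cite{BK}. Buss and Thapen~\cite{BT} proposed formulas with a supercritical size--height tradeoff as new candidates. Simulations of all of resolution were known only after the formula is modified~\cite{BKS,HBPV,BHJ,BS,BY}, and restarts were known to help solvers with restricted heuristics~\cite{LFVPG}.

Bonet and Buss asked whether resolution is polynomially simulated by DPLL with clause learning, by regWRTI, or by pool resolution with or without degenerate inferences. The present paper answers the question for each of these systems, with DPLL understood as in~\cite{BHJ}. Our main result is that the answer is negative for pool resolution, regWRTI, regWRTL and DPLL with clause learning. For degenerate pool resolution the answer is positive. We also show that the separation for regWRTI cannot be made exponential: every resolution refutation of size $s$ yields a regWRTI refutation of size $2^{O(\log^7s)}$. Thus the upper bound of~\cite{BB} extends to all formulas with short resolution refutations if one pays with degenerate inferences, or with w-resolution and quasipolynomial size. Some such price is necessary.

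Several questions remain open. Our lower and upper bounds for regWRTI do not match. The simulations use weakened inferences and non-greedy search, so they do not subsume the upper bounds of~\cite{BB,BBJ,BK}. An exponential separation remains possible for pool resolution itself and for greedy DPLL. The lower bound concerns searches that refute both branches of a decision before undoing it. We make no claim about solvers that backjump over unfinished decisions, which Beame and Sabharwal~\cite{BS} treat as a different model.

Section~\ref{prelim} defines the proof systems and the formulas and states the theorems. Section~\ref{lower} proves the lower bound. The main idea is that a path through a small pool refutation splits into few pieces, each of which is a single step or never mentions some moderately large set of variables. Our formulas allow almost no progress within such a piece. Section~\ref{quasi} gives the quasipolynomial simulation, and Section~\ref{degen} treats degenerate inferences.

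\section{Preliminaries and main results}\label{prelim}

Clauses contain no complementary literals. Assignments are partial unless called total, and an assignment \emph{falsifies} a clause if it makes all its literals false. The \emph{size} of a refutation is its number of clause occurrences. Logarithms are base~2.

\begin{definition}
Let $x$ be a literal and let $A,B$ be clauses with $\overline x\notin A$ and $x\notin B$. The \emph{w-resolution} inference on $x$ derives $(A\setminus\{x\})\cup(B\setminus\{\overline x\})$. If $x\in A$ and $\overline x\in B$, this is a \emph{resolution} inference and its conclusion is the \emph{resolvent}. The \emph{degenerate} inference on $x$ derives the resolvent in that case, and otherwise derives a premise containing neither $x$ nor $\overline x$. (How ties are broken will not matter.)
\end{definition}

The \emph{postorder} of an ordered binary tree lists the left subtree, then the right subtree, then the root.

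\begin{definition}
A \emph{pool refutation} of a set of clauses $\Gamma$ is an ordered binary tree of resolution inferences that ends in the empty clause and uses no variable twice on a branch. Each leaf carries either an \emph{initial clause}, that is, a member of $\Gamma$, or a \emph{lemma}, that is, the clause at a node earlier in the postorder. Using w-resolution or degenerate inferences instead gives \emph{regWRTL} or \emph{degenerate pool} refutations. A \emph{regWRTI} refutation is a regWRTL refutation in which every lemma is an \emph{input lemma}: it was derived by a subtree of resolution inferences, each having a leaf as a premise.
\end{definition}

Unless stated otherwise, all inferences are on variables of $\Gamma$. This is automatic for pool resolution. For DPLL it says that the search branches on variables of its input.

We prove the lower bound in a slightly more general setting. A \emph{decision tree} is an ordered binary tree whose internal nodes are labeled with variables, none repeated on a branch. The two edges below a node labeled $x$ are marked $x=0$ and $x=1$, in either order. The path to a node $a$ defines an assignment $\alpha_a$.

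\begin{definition}
A \emph{search refutation} of $\Gamma$ is a decision tree on the variables of $\Gamma$, with a clause $C_a$ at each node $a$, such that:
\begin{enumerate}
\item[(a)] $\alpha_a$ falsifies $C_a$.
\item[(b)] If $a$ is labeled $x$, then $C_a$ includes the clause at one of its children, or their resolvent on $x$.
\item[(c)] If $a$ is a leaf, then $C_a$ includes an initial clause or the clause at a node earlier in the postorder.
\end{enumerate}
\end{definition}

Every regWRTL refutation is a search refutation. Indeed, the premises of a w-resolution inference with conclusion $C$ lie in $C\cup\{x\}$ and $C\cup\{\overline x\}$, so (a) follows by induction from the root. In particular, pool and regWRTI refutations are search refutations.

We next define the formulas. Let $r$ be a large integer, and put
\[
w=\lfloor r^{1/3}\rfloor,\qquad m=128w,\qquad n=mr.
\]
There are $n$ variables, divided into \emph{blocks} $B_1,\dots,B_m$ of size $r$. Let $I=\{1,\dots,m\}\times\{0,\dots,w\}$. A \emph{vertex} is a pair $(t,u)$ with $0\le t\le 2^r$ and $u\in I$. If $u=(i,j)$, the vertex has \emph{level} $t$ and \emph{reads} the block $B_i$. There are at most $4^r$ vertices.

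Each vertex $v$ is given a set $S_v$ of variables. For a set $J$ of vertices, $\partial J$ denotes the set of variables that lie in $S_v$ for exactly one $v\in J$.

\begin{lemma}\label{exist}
For large $r$ there are sets $S_v$ and a map $h\colon\mathbb F_2^r\to I$ such that
\begin{enumerate}
\item[(a)] $|S_v|\le64r$ for all $v$;
\item[(b)] $|\partial J|\ge8r|J|$ whenever $|J|\le2w$;
\item[(c)] $h$ maps every affine subspace of dimension $w$ onto $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put each variable into each $S_v$ independently with probability $\delta=1/(4w)$, so that $\delta n=32r$. By the Chernoff bound, (a) fails with probability at most $4^re^{-32r/3}$. If $|J|=j\le2w$, each variable lies in $\partial J$ with probability $j\delta(1-\delta)^{j-1}\ge j\delta/2$. So $|\partial J|$ has mean at least $16rj$, and (b) fails with probability at most $\sum_{j\ge1}4^{rj}e^{-2rj}$. For a uniformly random $h$, (c) fails with probability at most $2^{r(w+1)}|I|e^{-2^w/|I|}$. All three bounds tend to~0.
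\end{proof}

Fix such sets and such a map, and fix a vertex $v^*$ of level $2^r$. Write $P_v$ for the sum modulo~2 of the variables in $S_v$.

\begin{definition}
The \emph{pointer chasing formula} $\PC_r$ consists of the following constraints. Each is expressed by one clause for every assignment to its variables that violates it.
\begin{enumerate}
\item[($\alpha$)] $P_{v^*}=1$.
\item[($\beta$)] $P_v=0$, for each vertex $v$ of level 0.
\item[($\gamma$)] If $P_v=1$ and $B=b$, then $P_{(t-1,h(b))}=1$. There is one such constraint for each vertex $v$ of level $t\ge1$ and each $b\in\mathbb F_2^r$, where $B$ is the block read by $v$.
\end{enumerate}
\end{definition}

Replacing many variables by parities of a few, along an expander, is Razborov's hardness condensation~\cite{Raz}; see also~\cite{BN}. Here the same variables also serve directly as the pointers.

Our main result is the following.

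\begin{theorem}\label{main}
The formula $\PC_r$ has $2^{O(r)}$ clauses and a resolution refutation of size $2^{O(r)}$. For large $r$, every search refutation of $\PC_r$ has size greater than $2^L$, where
\[
L=\left\lfloor\frac{r\log r}{20\log\log r}\right\rfloor.
\]
Hence none of pool resolution, regWRTI and regWRTL polynomially simulates resolution.
\end{theorem}

In terms of the upper bound $s=2^{O(r)}$, the lower bound is $s^{\Omega(\log\log s/\log\log\log s)}$. The clause learning algorithms DLL-L-UP and DLL-Learn of~\cite{BHJ} are polynomially simulated by regWRTL, so they need superpolynomial time on $\PC_r$ whatever choices they make. With restarts, polynomial time suffices~\cite{PD}.

The other two theorems show that this result is limited both in size and in scope.

\begin{theorem}\label{quasithm}
If $\Gamma$ has a resolution refutation of size $s$, then it has a regWRTI refutation of size $2^{O(\log^7s)}$.
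\end{theorem}

\begin{theorem}\label{polythm}
If $\Gamma$ has a resolution refutation of size $s$, then it has refutations of size $s^{O(1)}$
\begin{enumerate}
\item[(a)] in degenerate pool resolution, and
\item[(b)] in regWRTI, if inferences on variables not occurring in $\Gamma$ are allowed.
\end{enumerate}
\end{theorem}

Neither part adds clauses to $\Gamma$. Part (a) uses degenerate pool resolution as defined in~\cite{BB,BK}, where a discarded premise need not be falsified by its branch. If every clause must be falsified by its branch, the refutation is a search refutation and Theorem~\ref{main} applies instead.

\section{Proof of main theorem}\label{lower}

We begin with the upper bound. Each constraint has at most $129r$ variables, so there are $2^{O(r)}$ clauses. By induction on the level of $v$, we derive, for each assignment to $S_v$ with $P_v=1$, a clause that it falsifies. At level 0 these are the clauses~($\beta$). At level $t\ge1$, extend the assignment by a decision tree that queries the block read by $v$, finding a value $b$, and then queries $S_{v'}$ for $v'=(t-1,h(b))$. Each leaf falsifies a clause~($\gamma$) if $P_{v'}=0$, and a clause already derived if $P_{v'}=1$. Resolving along this tree gives the required clause in $2^{O(r)}$ steps. A last decision tree on $S_{v^*}$ gives the empty clause.

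For the lower bound, suppose that $\mathcal T$ is a search refutation of $\PC_r$ with at most $2^L$ nodes. We first remove its wide clauses by a restriction. We then show that every walk through $\mathcal T$ splits into fewer than $2^r$ pieces. Finally we construct a walk along which an adversary loses at most one level per piece.

We use the standard closure operation for expanders~\cite{ABRW,Raz,BN}. Let $X$ be a set of at most $8rw$ variables. Call a set $J$ of vertices \emph{confined to} $X$ if $|J|\le2w$ and $\partial J\subseteq X$. Lemma~\ref{exist}(b) then gives $|J|\le w$. Since $\partial(J\cup J')\subseteq\partial J\cup\partial J'$, a union of two confined sets is confined. So there is a largest confined set, denoted $\cl(X)$. It has at most $w$ members, is monotone in $X$, and contains every $v$ with $S_v\subseteq X$.

\begin{lemma}\label{extend}
Let $X\subseteq X'$ with $|X'|\le8rw$, and let $\sigma$ be a total assignment. Prescribe any values for the $P_v$ with $v\in\cl(X')\setminus\cl(X)$. Then some total assignment has these values and agrees with $\sigma$ on $X$ and on all $P_v$ with $v\in\cl(X)$.
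\end{lemma}

\begin{proof}
Otherwise some of these linear equations sum to $0=1$. Let $J\subseteq\cl(X')$ be the set of vertices whose equations are used. Then $\partial J\subseteq X$, so $J\subseteq\cl(X)$. But then $\sigma$ satisfies every equation used, which is impossible.
\end{proof}

At each internal node of $\mathcal T$, call the edge to the smaller subtree \emph{light}, breaking ties to the left. A branch has at most $L$ light edges. Let $k=\lceil12L/\log r\rceil$.

\begin{lemma}\label{restrict}
There is an assignment $\rho$ with the following properties. Its variables are called \emph{fixed}, and the others \emph{free}.
\begin{enumerate}
\item[(a)] $\rho$ satisfies every clause of $\mathcal T$ with more than $rw$ literals.
\item[(b)] At most $512L$ variables are fixed, and at most $r/2$ in each block.
\item[(c)] $\cl(\dom\rho)=\emptyset$.
\item[(d)] On each branch, fewer than $k$ light edges leave nodes labeled with fixed variables.
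\end{enumerate}
\end{lemma}

\begin{proof}
Fix each variable independently with probability $p=2L/(rw)$, to a random value. For large $r$ we have $p\le r^{-1/4}$. Property (a) fails with probability at most $2^L(1-p/2)^{rw}\le(2/e)^L$. Since $pn=256L$, property (b) fails with probability at most $e^{-256L/3}+m2^rp^{r/2}$. By Lemma~\ref{exist}(b), property (c) fails with probability at most $\sum_{j\ge1}4^{rj}p^{8rj}$. There are at most $2^L$ branches, each with at most $2^L$ sets of light edges, so (d) fails with probability at most $2^{2L}p^k\le2^{-L}$. All these bounds tend to~0.
\end{proof}

\begin{definition}
A \emph{walk} is a sequence of nodes of $\mathcal T$ that starts at the root and makes two kinds of moves. It may go from a node $a$ labeled $x$ to a child $a'$ with $C_{a'}\subseteq C_a\cup\{x,\overline x\}$. It may also \emph{jump} from a leaf $a$ to an earlier node $a'$ with $C_{a'}\subseteq C_a$.

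The walk \emph{enters} a node $b$ if it visits the subtree rooted at $b$. In that case, a variable is \emph{hidden at} $b$ if it labels a proper ancestor of $b$ and does not occur in the first clause visited in that subtree.
\end{definition}

Every move goes backward in the postorder, and every subtree is an interval of the postorder. So the visits to a subtree are consecutive. The next lemma is the key property of search refutations.

\begin{lemma}\label{hidden}
\begin{enumerate}
\item[(a)] A variable hidden at $b$ labels no node in the subtree of $b$, and occurs in no clause that the walk visits there.
\item[(b)] If the walk enters both children of a node labeled $x$, then $x$ is hidden at the left child.
\end{enumerate}
\end{lemma}

\begin{proof}
No variable is repeated on a branch, and a move can introduce only the variable labeling the node it leaves. This gives (a). In (b), the two subtrees are adjacent intervals, so the walk jumps directly from a leaf $a$ of the right subtree to a node $a'$ of the left subtree. Since $C_{a'}\subseteq C_a$, both $\alpha_a$ and $\alpha_{a'}$ falsify $C_{a'}$. They give $x$ opposite values, so $x$ does not occur in $C_{a'}$.
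\end{proof}

Call an entered node $b$ \emph{stalled} if some block has at least $2w$ free variables hidden at $b$. Let $V$ be the set of entered nodes with no stalled proper ancestor. It is a subtree of $\mathcal T$ containing the root.

\begin{lemma}\label{count}
For every walk, $|V|<2^r$.
\end{lemma}

\begin{proof}
Call a node a \emph{fork} if both its children are in $V$. For a leaf $b$ of $V$, consider the forks on the path to $b$. Let $F_1$ be the set of free variables labeling forks where the path turns left. Let $F_2$ be the set of fixed variables labeling forks where it takes the light edge. These two sets determine the choice at every fork, and hence determine $b$.

By Lemma~\ref{hidden}, all but at most one of the variables in $F_1$ are hidden at the parent of $b$. The parent is not stalled, so $|F_1|\le2wm$. There are therefore at most $(n+1)^{2wm}=2^{o(r)}$ choices for $F_1$. By Lemma~\ref{restrict}(b) and (d), the number of choices for $F_2$ is at most
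\[
(512eL/k)^k\le(120\log r)^k\le2^{0.6r+o(r)}.
\]
Each branch has at most $n+1$ nodes, so $|V|\le2^{0.6r+o(r)}$.
\end{proof}

We now describe the adversary. Its \emph{memory} is an assignment $\mu\supseteq\rho$ to at most $3rw$ variables. A block is \emph{full} if fewer than $2w$ of its variables are outside $\dom\mu$. Let $X(\mu)$ be the union of $\dom\mu$ and the full blocks. A full block has more than half its variables in $\dom\mu$. So $|X(\mu)|\le6rw$, and fewer than $6w$ of the $m$ blocks are full.

The adversary also keeps a total assignment $\sigma\supseteq\mu$ and a growing set of \emph{active} vertices. It maintains two invariants.
\begin{enumerate}
\item[(I1)] For $v\in\cl(X(\mu))$, we have $P_v=1$ under $\sigma$ if and only if $v$ is active.
\item[(I2)] If an active vertex of level $t\ge1$ reads a full block $B$, then the vertex $(t-1,h(\sigma|_B))$ is active.
\end{enumerate}
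Initially $\mu=\rho$ and only $v^*$ is active. The invariants then hold vacuously, by Lemma~\ref{restrict}(b) and (c). They are preserved when free variables are dropped from $\mu$.

As long as no vertex of level 0 is active, $\mu$ falsifies no initial clause. Indeed, suppose that $\mu$ assigns all variables of a constraint. Then the vertices of the constraint lie in $\cl(X(\mu))$, and its block, if it has one, is full. So (I1) and (I2) show that $\sigma$ satisfies the constraint.

\begin{lemma}\label{answer}
Suppose that $|\dom\mu|<3rw$ and $z\notin\dom\mu$. Let $B^*$ be a block that is not full even after $z$ is added to the memory. Then the adversary can add a value for $z$ to $\mu$ and restore the invariants. Each newly active vertex reads $B^*$, and is one level below a previously active vertex that reads a different block.
\end{lemma}

\begin{proof}
Let $X$ and $X'$ be the sets $X(\mu)$ before and after $z$ is added. Let $\Sigma$ be the set of total assignments that agree with $\sigma$ on $X$ and satisfy (I1) on $\cl(X')$ for the currently active vertices. By Lemma~\ref{extend}, $\Sigma$ is a nonempty affine space. If no block becomes full, replace $\sigma$ by any member of $\Sigma$, and take the value of $z$ from it.

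Otherwise the block $B\ne B^*$ containing $z$ becomes full, so exactly $2w$ of its variables are outside $X$. Since $|\cl(X')|\le w$, the projection of $\Sigma$ to $B$ has dimension at least $w$. Let $B^*=B_i$. Among the $w+1$ pairs $u=(i,j)$, choose one such that $\cl(X')$ contains no vertex of the form $(t,u)$. By Lemma~\ref{exist}(c), some $\sigma'\in\Sigma$ has $h(\sigma'|_B)=u$. Replace $\sigma$ by $\sigma'$, and take the value of $z$ from it. For each active vertex of level $t\ge1$ that reads $B$, activate $(t-1,u)$.

The new active vertices are outside $\cl(X')$, so (I1) holds. They read a block that is not full, and $\sigma$ is unchanged on the blocks that were already full. So (I2) holds too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We construct a walk such that, at each node $a$, the memory consists of $\rho$ and the values falsifying $C_a$. By Lemma~\ref{restrict}(a) and (b), it has at most $rw+512L<3rw$ variables.

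If $a$ is a leaf and $C_a$ includes an initial clause, the walk stops. At any other leaf it jumps. If $a$ is internal and $C_a$ includes the clause of a child, it moves to that child. Otherwise $C_a$ includes the resolvent of the children on the variable $z$ labeling $a$. If $z$ is fixed, we use its value under $\rho$. If $z$ is free, we obtain a value from Lemma~\ref{answer}. The walk moves to the child whose clause is now falsified. After each move, we drop the free variables that are not in the new clause.

It remains to specify the block $B^*$ in Lemma~\ref{answer}. Suppose that $a$ lies in the subtree of a stalled node $b\in V$; the walk so far determines whether this is the case. Then we use a block with $2w$ free variables hidden at $b$, and we use the same block throughout that subtree. By Lemma~\ref{hidden}(a), this block is not full even after $z$ is added. Outside such subtrees, we use any block that is not full after $z$ is added.

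The walk splits into at most $|V|$ pieces. A piece is either a single visit to a node of $V$ that is not stalled, or the entire visit to the subtree of a stalled node of $V$. In a piece of the first kind, the least level of an active vertex drops by at most one. In a piece of the second kind, all newly active vertices read the same block $B^*$. By Lemma~\ref{answer}, each is therefore one level below a vertex that was active before the piece began. So again the least level drops by at most one.

By Lemma~\ref{count}, no vertex of level 0 ever becomes active. But the walk must stop, and when it does, $\mu$ falsifies an initial clause. This contradiction proves the theorem.
\end{proof}

\section{A quasipolynomial simulation}\label{quasi}

This section proves Theorems \ref{quasithm} and \ref{polythm}(b). Here and in Section~\ref{degen}, $\Pi$ is a resolution refutation of $\Gamma$ of size $s$, and $\ell=\lceil\log s\rceil$. The parameters of the previous sections are no longer in use. After discarding unused clauses, we may assume that $\Gamma$ has at most $s$ clauses and $n\le s$ variables. We may also assume that $s$ is large.

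Once a branch falsifies a known clause, all leaves below it can be closed at no cost. Each can then be used to learn one more clause, much as after a restart. This is the idea behind proof trace extensions and variable extensions~\cite{BKS,HBPV,BHJ}. Our task is to carry it out using only the clauses and variables of $\Gamma$.

We build a decision tree from left to right, identifying its nodes with their assignments. A clause is \emph{known} if it is initial or has been learned. A leaf is \emph{closed} by labeling it with a known clause that it falsifies. Let $\alpha$ be the leftmost open leaf, and let $C$ be the resolvent on $z$ of two known clauses. If $\alpha$ does not assign $z$ and does not satisfy $C$, we can \emph{learn} $C$ as follows. Extend $\alpha$ along left edges until $C$ is falsified, branch on $z$, and close the two children with the premises. This makes $C$ an input lemma and creates at most $n$ open leaves.

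When all leaves are closed, label the internal nodes by w-resolution. Every clause is then falsified by its node, so the result is a regWRTI refutation.

For a set $Z$ of variables, let $\Gamma^Z$ be obtained by eliminating the variables of $Z$ in order of index. To eliminate $z$ is to replace the clauses mentioning $z$ by their non-tautological resolvents on $z$. Then $|\Gamma^Z|\le s^{2^{|Z|}}$, and induction on $|Z|$ gives the following fact.
\begin{enumerate}
\item[($*$)] Suppose that $\mu$ assigns no variable of $Z$, and that $\mu\cup\beta$ falsifies a clause of $\Gamma$ for every $\beta\in\{0,1\}^Z$. Then $\mu$ falsifies a clause of $\Gamma^Z$.
\end{enumerate}

Fix $c\ge2$. Call $\alpha$ \emph{saturated} if, for every set $Z$ of at most $c$ variables not assigned by $\alpha$, all clauses of $\Gamma^Z$ not satisfied by $\alpha$ are known. Extensions of a saturated assignment are saturated. The next lemma uses the method of Bonet and Buss~\cite{BB}: at each open leaf, either learn a new clause from a fixed list, or finish the leaf.

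\begin{lemma}\label{saturate}
If every saturated leaf can be closed by a subtree of size at most $M$, then $\Gamma$ has a regWRTI refutation of size $O(Mn(n+1)^cs^{2^c})$.
\end{lemma}

\begin{proof}
If the leftmost open leaf $\alpha$ is not saturated, take a counterexample $C\in\Gamma^Z$ with $Z$ minimal. Let $z$ be the last variable of $Z$. By minimality, $C$ is a resolvent on $z$ of two clauses of $\Gamma^{Z\setminus\{z\}}$. Neither is satisfied by $\alpha$, so both are known. Learn $C$. This can happen at most $(n+1)^cs^{2^c}$ times.
\end{proof}

\begin{definition}
A \emph{task} consists of a saturated assignment $\alpha$ and an extension $\alpha^+$ of it to a set $Z_0$ of at most two more variables. The assignment $\alpha^+$ is the leftmost open leaf, and it falsifies a known clause, called the \emph{escape}. To \emph{solve} the task is to build a subtree at $\alpha^+$, with all leaves closed, after which $\alpha$ falsifies a known clause.
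\end{definition}

\begin{lemma}\label{chain}
A saturated leaf $\gamma_0$ can be closed by solving at most $n$ tasks. In each of them, $\alpha$ extends $\gamma_0$, and $\alpha^+$ adds to $\gamma_0$ only variables of one initial clause not satisfied by $\gamma_0$.
\end{lemma}

\begin{proof}
Take such a clause, with unassigned literals $l_1,\dots,l_j$. If $j=0$, close the leaf. Otherwise let $\gamma_i$ extend $\gamma_0$ by making $l_1,\dots,l_i$ false. Branch on these literals in order, with the false side on the left. From left to right, the leaves are $\gamma_j$ and then $\gamma_{i-1}\cup\{l_i=1\}$ for $i=j,\dots,1$.

At $\gamma_j$, the initial clause is an escape, and we solve the task with $\alpha=\gamma_{j-1}$. On reaching $\gamma_{i-1}\cup\{l_i=1\}$, we know a clause falsified by $\gamma_{i-1}$. If $i\ge2$, we use it as the escape and solve the task with $\alpha=\gamma_{i-2}$. If $i=1$, it closes the leaf.
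\end{proof}

We solve tasks by viewing derivations as strategies for a prover who queries and forgets variables~\cite{Pud}.

\begin{definition}
A \emph{strategy} for a task is a dag of \emph{states}. Each state has a \emph{memory}, which is an assignment extending $\alpha$; the start state has memory $\alpha$. The memory of a \emph{terminal} state falsifies a known clause. Every other state queries a variable outside its memory and has a successor for each answer. The successor's memory is included in the old memory together with the answer.

A \emph{schedule} is a decision tree below $\alpha^+$ with a distinct leaf for each non-terminal state. That leaf must be consistent with the state's memory and must not assign its query variable. Along every play, the leaves must move from right to left.
\end{definition}

\begin{lemma}\label{schedule}
A strategy with a schedule of size $M$ gives a solution of the task of size $O(nM)$.
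\end{lemma}

\begin{proof}
Process the leaves from left to right, obtaining for each state a known clause falsified by its memory. Consider a state that queries $z$. We already have such clauses for its two successors. If one of them omits $z$, use it. Otherwise learn their resolvent at the state's leaf. Close all other leaves with the escape. The start state gives a known clause falsified by $\alpha$.
\end{proof}

The basic component of our strategies is a \emph{run}. Its parameters are disjoint sets $Z$ and $Y$ of variables outside the current memory. The prover never queries these variables during the run. He presumes that $Y$ is all ones, and follows $\Pi$ for all values of $Z$ at once.

More precisely, for each $\beta\in\{0,1\}^Z$ he keeps a clause $C_\beta$ of $\Pi$ that is falsified by $\beta$, his memory and $Y=1$ together. At first every $C_\beta$ is the empty clause. He repeatedly takes the first $\beta$ for which $C_\beta$ is not initial, and replaces $C_\beta$ by its falsified premise. He queries the resolution variable if it has no value yet. He remembers only his original memory and the values needed to falsify the current clauses. After at most $2^{|Z|}s$ queries, all the $C_\beta$ are initial. If $|Z|\le c$ and $Y$ is then found to be all ones, the state is terminal, by ($*$) and saturation.

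\begin{proof}[Proof of Theorem~\ref{polythm}(b)]
Take $c=2$, and solve each task by a run with $Z=Z_0$ and $Y=\emptyset$. Its states are tuples of at most four clauses of $\Pi$, so there are at most $s^4$ of them. Schedule them in topological order on the complete tree on $4\ell$ new variables. Lemmas \ref{saturate}--\ref{schedule} give a refutation of polynomial size.
\end{proof}

For Theorem~\ref{quasithm} the schedule must use variables of $\Gamma$. Branching on the variables in $Z$ gives only $2^{|Z|}$ leaves, which is too few for a run. Branching on $Y$ gives enough, but the presumption $Y=1$ may turn out to be false. In that case the prover has gained a zero. He will collect zeros until he holds a value for almost every variable.

Let $k=2\ell$, and let $q$ be least with $2^q\ge(2k+3)(k+2)$. Put
\[
c=2q+4,\qquad K=2^c=\Theta(\ell^4),\qquad d=2K\ell,\qquad\Lambda=22K.
\]
We first make the clauses of $\Pi$ narrow, by the argument of~\cite{CEI,BW}.

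\begin{lemma}\label{narrow}
Below any leaf there is a decision tree of size $2^{O(\ell^7)}$ with the following property. At each of its leaves, if $\nu$ variables are unassigned, then every clause of $\Pi$ not yet satisfied has at most $\nu/(2\Lambda)$ unassigned variables.
\end{lemma}

\begin{proof}
We work in stages. In a stage that begins with $\nu_0$ unassigned variables, call a clause \emph{fat} if it is not satisfied and has more than $\nu_0/(4\Lambda)$ unassigned variables. Branch on an unassigned literal that occurs in the most fat clauses. Repeat until fewer than $\nu_0/2$ variables remain, in which case a new stage begins, or else no fat clause remains, in which case we stop.

The chosen literal occurs in at least a $1/(8\Lambda)$ fraction of the fat clauses. So a branch makes the chosen literal true $O(\Lambda\ell)$ times in a stage, and a stage has $(n+1)^{O(\Lambda\ell)}=2^{O(\ell^6)}$ leaves. Each branch passes through $O(\ell)$ stages.
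\end{proof}

\begin{proof}[Proof of Theorem~\ref{quasithm}]
Apply Lemma~\ref{narrow} at each saturated leaf. Close the resulting leaves with $\nu\le100kd$ by complete trees, of size $2^{O(\ell^6)}$. Apply Lemma~\ref{chain} at the others. By Lemmas \ref{saturate} and~\ref{schedule}, it suffices to give a strategy with a schedule of size $2^{O(\ell^5)}$ for each resulting task.

\medskip\noindent\emph{The variables.}
Let $W$ be the set of variables not assigned by $\alpha^+$. Then $|W|\ge\nu/2\ge50kd$, and each clause of $\Pi$ not satisfied by $\alpha$ has at most $|W|/\Lambda$ variables in $W$. Such a clause meets a random $4d$-element subset of $W$ in $2\ell$ or more variables with probability at most
\[
\binom{4d}{2\ell}\Lambda^{-2\ell}\le(4eK/\Lambda)^{2\ell}<1/s.
\]
So we can fix a set $R\subseteq W$ of size $4d$ that meets each such clause in fewer than $2\ell$ variables. Split it into halves $R_1$ and $R_2$. From $W\setminus R$ choose disjoint sets $Q$ and $Q'$ of size $q$, and one more variable $z^*$. Let $X$ be the rest of $W$; then $|X|\ge4d(k+1)$.

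The prover will never query a variable in $Z^*=Z_0\cup Q\cup Q'\cup\{z^*\}$. To \emph{concatenate} at most $2^q$ trees using $Q$ or $Q'$ is to hang them, from right to left, at the leaves of the complete tree on that set.

We first give a schedule whose leaves, called \emph{slots}, may be shared by many states. Each play uses its slots strictly from right to left. We remove the sharing at the end.

\medskip\noindent\emph{Steps.}
Suppose that the memory consists of $\alpha$, zeros on a set $H\subseteq X$, and an assignment with fewer than $k$ ones to a set $U\subseteq X\setminus H$. Let $Z$ be $Z^*$ together with at most one variable of $X\setminus(H\cup U)$, so that $|Z|\le c$. A \emph{step} adds a given variable $u\in X\setminus(H\cup U\cup Z)$ to $U$. It either restores this form of memory or reaches a terminal state. It uses $k+2$ consecutive trees.
\begin{enumerate}
\item The first tree is a single slot. There the prover queries $u$ and adds it to $U$. If he still has fewer than $k$ ones on $U$, the step is over. Otherwise let $\xi$ be his assignment to $U$, and let $Y$ be its set of $k$ ones.
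\item The second tree queries $U$ in a fixed order, stopping early only after $k+1$ ones. It has a slot for each of the $2^k$ assignments to $U$ that agree with $\xi$ outside $Y$. The prover forgets $Y$ and performs the run for $Z$ and $Y$. He makes its $j$th query in the $j$th of these slots from the right. There are enough slots, since $Ks\le2^k$. No variable of $H\cup U\cup Z$ is queried.
\item The last $k$ trees are single slots, in which he queries the variables of $Y$. If all answers are 1, the state is terminal. Otherwise he forgets the values acquired in the run, and has fewer than $k$ ones on $U$.
\end{enumerate}
A \emph{round} is the concatenation, using $Q'$, of the trees for at most $2k+3$ steps with the same $H$ and $Z$.

\medskip\noindent\emph{Collecting zeros.}
Let $X_e$ consist of the first $\min(|X|,2^e(k+1))$ variables of $X$. One round with $H=\emptyset$ and $Z=Z^*$ gives the prover an assignment to $X_0$ with at most $k$ ones. Suppose that he holds such an assignment to $X_e\ne X$. We show how he obtains one for $X_{e+1}$.

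Divide $X_e$ into $k+1$ \emph{rows} of length $\lambda=2^e$. The \emph{comb} of a row $y_1,\dots,y_\lambda$ is the tree whose rightmost branch sets $y_1=0,\dots,y_\lambda=0$. Its $i$th \emph{tooth} is the left child at which $y_i=1$. From right to left, the teeth come in the order $\lambda,\dots,1$. The schedule has a comb for each row, followed by one slot.

Some row is all zero in the prover's memory. He keeps that row, forgets the rest of $X_e$, and uses only that row's comb, starting with $U=\emptyset$. Before the $i$th tooth he forgets $y_i$. The tooth carries a round with
\[
H=\{y_1,\dots,y_{i-1}\},\qquad Z=Z^*\cup\{y_i\}.
\]
So the row variables assigned on the way to this tooth are either remembered with the same value or belong to $Z$. The round adds $y_{i+1}$ to $U$ if $i<\lambda$. It then adds the next $2k+2$ variables of $X_{e+1}$ outside the row, or as many as remain. After all the teeth, $U=X_{e+1}\setminus\{y_1\}$. In the slot following the combs he queries $y_1$. He now holds an assignment to $X_{e+1}$ with at most $k$ ones.

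\medskip\noindent\emph{The last queries.}
After at most $\ell$ such doublings, the prover holds an assignment to $X$ with at most $k$ ones. Fix $k+1$ disjoint rows of length $4d$ in $X$, and give each a \emph{final} comb. The prover uses the comb of a row that is all zero, and this time keeps the rest of his memory. Before the $i$th tooth he forgets $y_i$. The tooth carries two slots, concatenated using $Q'$. In them he queries $y_{i+1}$, if $i<4d$, and the $i$th variable of $R$. He remembers the answers whatever they are.

At the end his memory assigns every variable outside $Z^*\cup\{y_1\}$. Since $\Gamma$ is unsatisfiable, ($*$) and saturation show that the state is terminal. We have described at most $1+\ell(k+2)+(k+1)\le2^q$ top-level trees, and we concatenate them using $Q$. The result has size $2^{O(\ell^2)}$.

\medskip\noindent\emph{Separating the states.}
Consider a slot outside the final combs. A state in it is determined by a row, an assignment with at most $k$ ones, a tuple of at most $K$ clauses of $\Pi$, and the answers so far for $Y$. So the slot holds at most $(k+1)(n+1)^ks^K2^k\le2^d$ states. Each memory assigns at most $2\ell K=d$ variables of $R$, since these all come from its tuple of clauses.

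Below the slot, branch on $z^*$, and attach the complete trees on $R_1$ and $R_2$ to the two children. Each state uses a half of $R$ that does not contain its query variable. It is consistent with at least $2^d$ leaves there, so distinct leaves can be chosen greedily.

In a slot of a final comb, all memories have the same domain, and all states query the same variable. We may identify states with equal memories, leaving at most $(n+1)^k2^{8d}$ states. Separate them by a decision tree on the unassigned variables of that domain, with one branch for each memory.

We now have a schedule of size $2^{O(d)}=2^{O(\ell^5)}$, as required.
\end{proof}

\section{Pool resolution with degenerate inferences}\label{degen}

A degenerate inference can discard a premise. A clause may therefore be learned on a branch that satisfies it, and Lemma~\ref{hidden}(b) fails. We use this to carry out the same inference, at one place in the tree, for every value of the variables above that place.

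\begin{proof}[Proof of Theorem~\ref{polythm}(a)]
If $n<8\ell+8$, a complete decision tree gives a refutation of polynomial size. So assume $n\ge8\ell+8$. Since $\Gamma$ is unsatisfiable, $\sum_{C\in\Gamma}2^{-|C|}\ge1$, and some $N\in\Gamma$ has at most $\ell$ literals. Choose a set $X$ of $\ell+2$ variables not occurring in $N$, and let $X'$ consist of $X$ and the variables of $N$. Choose disjoint sets $D_1,D_2,D_3$ of $|X'|$ variables each, outside $X'$.

Write $\Pi=C_1,\dots,C_s$. For each $\beta\in\{0,1\}^{X'}$ and each $C_i$ not satisfied by $\beta$, we define a clause $C_{i,\beta}$. Each of its literals will belong to $C_i$ or be false under $\beta$. If $C_i$ is initial, let $C_{i,\beta}=C_i$. Otherwise let $C_i$ be derived by resolving on $z$. If $z\in X'$, copy the clause defined for the premise whose $z$-literal is false under $\beta$. If $z\notin X'$, consider the clauses defined for the two premises. Copy one that omits $z$ if possible, and otherwise take their resolvent.

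Let $i(\beta)$ be least such that $\beta$ falsifies $C_{i(\beta),\beta}$; it exists because $C_s$ is empty. This clause is either initial or a resolvent of two earlier ones. Each earlier $C_{i,\beta}$ has a literal outside $X'$.

We first build a tree $\mathcal L$ that learns all these earlier clauses and has conclusion $N$. Take the complete tree on $X$, and allot three of its leaves to each of $i=1,\dots,s$, from left to right. At these three leaves attach the complete trees on $D_1$, $D_2$ and $D_3$. Index the leaves of each by the assignments $\beta$.

Suppose that $i<i(\beta)$ and that $C_{i,\beta}$ was formed as a resolvent on $z$. Choose a literal $y\in C_{i,\beta}$ outside $X'$, and a set $D_j$ containing neither $z$ nor the variable of $y$. At leaf $\beta$ of the $D_j$-tree allotted to $i$, place two inferences. The upper one derives $C_{i,\beta}$ from its two premises, which are initial or were learned further to the left. The lower one is the degenerate inference on $y$ with premises $C_{i,\beta}$ and $N$, whose conclusion is $N$.

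Label all other leaves with $N$. Every remaining inference of $\mathcal L$ has both premises equal to $N$ and is on a variable not occurring in $N$, so its conclusion is $N$. No branch of $\mathcal L$ repeats a variable or uses a variable of $N$.

Now take a complete decision tree on $X'$ that queries the variables of $N$ first and whose leftmost branch falsifies $N$. At the node where $N$ first becomes false, replace the subtree by $\mathcal L$. At each remaining leaf $\beta$, place $C_{i(\beta),\beta}$. It is either initial or derived by one resolution, on a variable outside $X'$, from clauses that are initial or learned in $\mathcal L$. Label the remaining nodes by degenerate inferences. By induction from the leaves, each of these clauses is falsified by its node, so the root carries the empty clause. The size is $O(2^{|X|+|X'|})=O(s^3)$.
\end{proof}

\end{document}
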